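# Sharp regularity thresholds for the $L^p$ boundedness of wave operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_0$ be an operator of order $2m$ on $\mathbb R^n$, $n\ge3$, such as $-\Delta$, $(-\Delta)^m$ or $\Delta^2-\Delta$. We determine how much Sobolev regularity a decaying potential needs for the wave operators of $H_0+V$ to be bounded on $L^p$. The answer is $(n-1)|\frac12-\frac1p|-(2m-1)$ derivatives, for every $1\le p\le\infty$, with the endpoint included. In particular, the $L^1\to L^\infty$ dispersive estimate for $-\Delta+V$ holds with $(n-3)/2$ derivatives in every dimension, matching the counterexample of Goldberg and Visan. We also show that the wave operators of $\Delta^2+\Delta+V$ are unbounded on $L^p$ for every $p\ne2$ and every nonzero, bounded, compactly supported $V$.

## 1. Introduction

Throughout, $n\ge3$ and
$$H_0=P(-\Delta),\qquad P(t)=a_\ell t^\ell+\dots+a_mt^m,\qquad 1\le\ell\le m,\quad a_j\ge0,\quad a_\ell a_m>0 .$$
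The only exception is Theorem 4. Let $H=H_0+V$ and $W_\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}$. Since $\varphi(H)P_{ac}(H)=W_\pm\varphi(H_0)W_\pm^*$, bounds for $W_\pm$ on $L^p$ transfer dispersive and multiplier estimates from $H_0$ to $H$.

Put $N=\lfloor n/2\rfloor+1$. We use two hypotheses.

**(H1)** $V$ is real, $|V(x)|\lesssim\langle x\rangle^{-\beta}$ for some $\beta>n+N$, and $H$ has no positive eigenvalues. The last condition is automatic for $m=1$.

**(H2)** $n>2\ell$, and zero is regular: the equation $u+H_0^{-1}Vu=0$ has no nonzero bounded solution.

### Previous results

For $-\Delta+V$ with zero regular, Yajima [Y1, Y2] proved boundedness on all $L^p$ under decay assumptions and the condition $\mathcal F(\langle x\rangle^\sigma V)\in L^{(n-1)/(n-2)}$. Beceanu and Schlag [BS] substantially weakened the hypotheses for $n=3$. Erdoğan and Green [EG2, EG3] treated $(-\Delta)^m$ for $n>2m$, and Wan and Yao [WY] treated $\Delta^2-\Delta$ for $n\ge5$.

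For $n>4m-1$ these results rest on Fourier–Lebesgue conditions. On the Sobolev scale they require more than
$$\frac n{n-1}\Big(\frac{n+1}2-2m\Big)$$
derivatives. For $n=4m-1$ and $m\ge2$ they require some positive regularity. Yajima's condition is still the high-energy input in the recent work [CMY].

Goldberg and Visan [GV] showed that the dispersive estimate of Journé, Soffer and Sogge [JSS] can fail for compactly supported $V\in C^s$ when $s<(n-3)/2$. The estimate is known with $(n-3)/2$ derivatives for $n=5,7$ [EG1], and with slightly more for $n=4,5$ [CCV].

For $p>2$, Erdoğan, Goldberg and Green [EGG] showed that $L^p$ boundedness of $W_\pm$ can fail for $V\in C_c^s$ when $s<\frac{n+1}2-2m-\frac np$. They suggested that the known sufficient condition is not sharp, and that the regularity required at $n=4m-1$ is an artifact.

### Results

For $1\le p\le\infty$, $p\ne2$, define $q\in[2,\infty)$ and $s_p$ by
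$$\frac1q=\Big|\frac12-\frac1p\Big|,\qquad s_p=\frac{n-1}q-(2m-1).$$
Let $W^{s,q}$ be the Bessel potential space. Let $\chi$ be smooth and radial, with $\chi=1$ on $|\xi|\le1$ and $\chi=0$ on $|\xi|\ge2$.

**Theorem 1.** *Assume (H1). If $s_p>0$, assume also that $\langle x\rangle^3V\in W^{s_p,q}$.*

*(a) For every $\lambda_0>0$, the operators $W_\pm(1-\chi(D/\lambda_0))$ are bounded on $L^p$.*

*(b) If (H2) holds, then $W_\pm$ and $W_\pm^*$ are bounded on $L^p$.*

**Theorem 2.** *Let $0\le s<s_p$. In the Banach space of real $C^s$ functions supported in $\Omega=\{1\le|x|\le2\}$, the potentials for which $W_\pm$ are unbounded on $L^p$ form a residual set. All sufficiently small potentials in this space satisfy (H1) and (H2).*

Since $C_c^{s'}\subset W^{s,q}$ for $s'>s$, the exponent $s_p$ cannot be lowered. The counterexamples in [EGG] reach $s_p-1/p$, so for finite $p$ the known necessary condition was not sharp either.

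**Corollary 3.** *Assume (H1) and (H2).*

1. *If $\langle x\rangle^3V\in H^{\frac{n+1}2-2m}$, then $W_\pm$ are bounded on $L^p$ for all $1\le p\le\infty$. No smoothness is needed when $n\le4m-1$.*
2. *If $H_0=-\Delta$ and $\langle x\rangle^3V\in H^{(n-3)/2}$, then $\|e^{-itH}P_{ac}(H)\|_{1\to\infty}\lesssim|t|^{-n/2}$.*
3. *Without any smoothness, $W_\pm$ are bounded on $L^p$ for $|\frac12-\frac1p|\le\frac{2m-1}{n-1}$. This range cannot be enlarged.*

For $\Delta^2-\Delta+V$, boundedness on all $L^p$ therefore needs no smoothness when $3\le n\le7$, and exactly $(n-7)/2$ derivatives when $n\ge8$. Part (a) of Theorem 1 has no assumption at zero energy, so it can also be combined with low-energy results such as those in [CMY].

Wan and Yao [WY] also raised the problem of $\Delta^2+\Delta$. For this operator the answer is negative.

**Theorem 4.** *Let $H_0=\Delta^2+\Delta$, and let $V\neq0$ be real, bounded and compactly supported. Then $W_\pm$ are unbounded on $L^p$ for every $p\ne2$.*

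The sharpness claims concern regularity on the Sobolev scale. We have not optimized the decay of $V$. Our class does not contain the full Fourier–Lebesgue classes above, and we do not decide the case of the Hölder space $C^{s_p}$ when $s_p$ is not an integer.

**Method.** We start from Yajima's formula, which writes the Born terms as superpositions of isometries. The main new observation is the following. If the potential changes a large momentum transfer only slightly, then it changes its direction only slightly. A Cauchy–Schwarz inequality weighted by these angles replaces Yajima's use of Hausdorff–Young and loses no derivatives. For necessity, we transfer $L^p$ bounds from $W_\pm$ to the scattering amplitude, and then use a potential that converts a plane wave into a spherical wave.

## 2. Preliminaries

We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, $\bar d\xi=(2\pi)^{-n}d\xi$, $e_\xi(x)=e^{ix\cdot\xi}$, $\tau_yf=f(\cdot+y)$ and $L^2_\sigma=\langle x\rangle^{-\sigma}L^2$. Since $W_+f=\overline{W_-\bar f}$, we treat only $W=W_-$.

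"Bounded on $L^p$" means that $\|Tf\|_p\lesssim\|f\|_p$ on $L^2\cap L^p$. If $T$ is bounded on $L^2$, it suffices to check this when $\hat f\in C_c^\infty$: approximate $f$ by $\chi(D/R)(\chi(\cdot/R)f)$ and use Fatou's lemma. We always take such $f$.

Let $\Pi_1=\chi(D)$ and $\Pi_\rho=\chi(D/\rho)-\chi(2D/\rho)$ for $\rho=2,4,\dots$. Let $\Phi_\rho=\phi(D/\rho)$, where $\phi$ is smooth and radial, equals $1$ on $\frac14\le|\xi|\le4$, and is supported in $\frac18\le|\xi|\le8$.

We use Bernstein's inequality. If $g$ is supported in a ball of radius $O(\rho)$ in $\mathbb R^n$, then
$$\|g\|_{\mathcal FL^1}:=\|\check g\|_1\lesssim\sum_{|\alpha|\le N}\rho^{|\alpha|}\|\partial^\alpha g\|_\infty. \tag{2.1}$$
We also use its analogue on $\mathbb R^{2n}$.

Set
$$G_\lambda=(-\Delta-\lambda^2-i0)^{-1},\qquad R_\lambda=(H_0-P(\lambda^2)-i0)^{-1},\qquad K_\lambda=R_\lambda V.$$
As in [EG2, WY], we factor $R_{|\xi|}=Q(D,\xi)^{-1}G_{|\xi|}$, where
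$$Q(\eta,\xi)=\frac{P(|\eta|^2)-P(|\xi|^2)}{|\eta|^2-|\xi|^2},\qquad
|\partial^\alpha Q^{-1}|\lesssim_\alpha\frac{\varrho^{2-|\alpha|}}{P(\varrho^2)},\quad\varrho=|(\eta,\xi)|. \tag{2.2}$$

We use the following standard facts [A], [JK], [Hö, Ch. XIV]. For $\sigma>1$, the operator $G_\lambda:L^2_\sigma\to L^2_{-\sigma}$ is bounded uniformly in $\lambda\ge0$. For $\sigma>j+\frac12$,
$$\|\partial_\lambda^jG_\lambda\|_{L^2_\sigma\to L^2_{-\sigma}}\lesssim\lambda^{-1}\qquad(\lambda\ge1). \tag{2.3}$$
By (2.2), the bound (2.3) also holds for $R_\lambda$. If we write $f=\int_0^\infty f_\lambda\,d\lambda$ with $f_\lambda=(2\pi)^{-n}\int_{|\xi|=\lambda}\hat f(\xi)e_\xi\,dS$, the trace lemma gives
$$\int_0^\infty\|\langle x\rangle^{-1}f_\lambda\|_2^2\,d\lambda\lesssim\|f\|_2^2. \tag{2.4}$$

For $\lambda>0$ and $\frac n2<\sigma<\frac\beta2$, the operator $1+K_\lambda$ is invertible on $L^2_{-\sigma}$ exactly when $P(\lambda^2)$ is not an eigenvalue of $H$. If the energies in the support of $\hat f$ avoid zero and the eigenvalues, then
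$$Wf=\int\psi_\xi\,\hat f(\xi)\,\bar d\xi,\qquad\psi_\xi=(1+K_{|\xi|})^{-1}e_\xi. \tag{2.5}$$
The invertibility criterion and (2.5) also hold for $\Delta^2+\Delta$ away from the critical values $0$ and $-\frac14$. Away from these values the eigenvalues are discrete.

## 3. Born terms of the Laplacian

Put $\kappa=(n-3)/2$. For $\langle x\rangle^3V_j\in L^\infty$, define
$$B(V_1,\dots,V_J)f=\int_0^\infty G_\lambda V_J\cdots G_\lambda V_1f_\lambda\,d\lambda.$$
If the $V_j$ are $O(\langle x\rangle^{-\beta})$, this equals $\int G_{|\xi|}V_J\cdots G_{|\xi|}V_1e_\xi\,\hat f(\xi)\,\bar d\xi$.

**Proposition 5.** *For all $1\le p\le\infty$,*
$$\|B(V_1,\dots,V_J)\|_{p\to p}\le C^J\prod_{j=1}^J\|\langle x\rangle^3V_j\|_{H^\kappa}.$$

*Proof.* We may assume that the $V_j$ are Schwartz. Indeed, truncate and mollify $\langle x\rangle^3V_j$. The $H^\kappa$ norms stay bounded, and the potentials converge strongly as operators $L^2_{-3/2}\to L^2_{3/2}$.

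For $t\in\mathbb R^J$ and $\omega\in(S^{n-1})^J$, set
$$F(t,\omega)=\int_{(0,\infty)^J}e^{-ir\cdot t}\prod_{j=1}^Jr_j^{n-2}\,\hat V_j(k_j-k_{j-1})\,dr,\qquad k_j=r_j\omega_j,\quad k_0=0.$$

*Step 1: the $L^1$ norm of $F$.* Let $v_j^2=\sum_{|\gamma|\le2}|\partial^\gamma\hat V_j|^2$. Apply Plancherel's theorem with at most one derivative in each $r_j$. There are no boundary terms because $n\ge3$, and each $\hat V_j$ is differentiated at most twice. Hence
$$\|F(\cdot,\omega)\|_{L^1_t}^2\le C^J\int|F|^2\prod_j\langle t_j\rangle^2\,dt\le C^J\int\prod_jr_j^{2n-4}(1+r_j^{-2})\,v_j(k_j-k_{j-1})^2\,dr. \tag{3.1}$$

Put $\omega_0=0$. The function $\prod_j|\omega_j-\omega_{j-1}|^{-(n-3)}$ has integral at most $C^J$ over $(S^{n-1})^J$. Cauchy–Schwarz in $\omega$, together with $dk_j=r_j^{n-1}dr_j\,d\omega_j$, gives
$$\|F\|_1^2\le C^J\int_{\mathbb R^{nJ}}\prod_j\big(r_j|\omega_j-\omega_{j-1}|\big)^{n-3}(1+r_j^{-2})\,v_j(k_j-k_{j-1})^2\,dk.$$
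Now observe that
$$r_j|\omega_j-\omega_{j-1}|\le|k_j-k_{j-1}|+|r_j-r_{j-1}|\le2|k_j-k_{j-1}|.$$
Separating the cases $r_j\ge1$ and $r_j<1$, we obtain
$$\|F\|_1^2\le C^J\int\prod_j\big(|k_j-k_{j-1}|^{n-3}+|k_j|^{-2}\big)\,v_j(k_j-k_{j-1})^2\,dk.$$
Hardy's inequality gives $\int|k|^{-2}v_j(k-a)^2dk\lesssim\|\langle x\rangle^3V_j\|_2^2$, uniformly in $a$. Integrating in $k_J,k_{J-1},\dots,k_1$ in this order yields
$$\|F\|_1\le C^J\prod_j\|\langle x\rangle^3V_j\|_{H^\kappa}. \tag{3.2}$$

*Step 2: Yajima's formula [Y1].* Fix $\xi\ne0$. The value of $G_{|\xi|}V_J\cdots G_{|\xi|}V_1e_\xi$ at $x$ is
$$\lim_{\varepsilon\downarrow0}\,(2\pi)^{-nJ}\int e^{ix\cdot(\xi+k_J)}\prod_j\frac{\hat V_j(k_j-k_{j-1})}{|k_j|^2+2k_j\cdot\xi-i\varepsilon}\,dk.$$
This is a tensor product of distributions applied to a Schwartz function.

We may replace $\varepsilon$ by $\varepsilon|k_j|$ in the $j$th factor, because the two regularizations have the same limit in $\mathcal S'(\mathbb R^n)$. Away from $k=0$ this is clear in polar coordinates. On a test function multiplied by $\chi(k/\delta)$, both are $O(\delta^{n-2})$ uniformly in $\varepsilon$. For the first, use $|k|^2+2k\cdot\xi$ as a coordinate. For the second, the radial integral is the Cauchy integral of a function with support of length $O(\delta)$ and Lipschitz constant $O(\delta^{n-3})$.

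Insert the identity
$$\frac1{r(r+2\omega\cdot\xi-i\varepsilon)}=\frac ir\int_0^\infty e^{-it(r+2\omega\cdot\xi)-\varepsilon t}\,dt.$$
By (3.2) we may let $\varepsilon\to0$ and then integrate against $\hat f$. The result is
$$Bf(x)=\frac{i^J}{(2\pi)^{nJ}}\int_{(S^{n-1})^J}\int_{(0,\infty)^J}F(t_1,\dots,t_{J-1},t_J-x\cdot\omega_J,\omega)\,f\Big(x-2\sum_jt_j\omega_j\Big)\,dt\,d\omega. \tag{3.3}$$
Shifting $t_J$ gives
$$|Bf(x)|\le\iint|F(t,\omega)|\,\Big|f\Big(x-2(x\cdot\omega_J)\omega_J-2\sum_jt_j\omega_j\Big)\Big|\,dt\,d\omega.$$
The argument of $f$ is an isometric function of $x$. Minkowski's inequality and (3.2) finish the proof. ∎

From now on $\theta=2/q\in(0,1]$.

**Proposition 6.** *Let $\rho\ge2$. If $\hat V_j$ is supported in $|k|\le2\mu_j$, where $\mu_j\ge1$, then*
$$\|B(V_1,\dots,V_J)\Pi_\rho\|_{p\to p}\lesssim_J\prod_j\rho^{\theta-1}\mu_j^{\theta\kappa}\|\langle x\rangle^3V_j\|_q.$$

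*Proof.* We have
$$2\lambda G_\lambda^*g=\int_0^\infty\frac{g_\nu\,d\nu}{\nu-\lambda+i0}-(|D|+\lambda)^{-1}g.$$
The Hilbert transform is bounded on Hilbert-space-valued $L^2$. So (2.4) gives
$$\int_{\rho/2}^{2\rho}\|\langle x\rangle^{-1}G_\lambda^*g\|_2^2\,d\lambda\lesssim\rho^{-2}\|g\|_2^2.$$
Pair $B\Pi_\rho f$ with $g$. Use this estimate for the leftmost resolvent, (2.3) for the others, and (2.4) for $f$. For arbitrary $V_j$ we get
$$\|B(V_1,\dots,V_J)\Pi_\rho\|_{2\to2}\lesssim\prod_j\rho^{-1}\|\langle x\rangle^3V_j\|_\infty. \tag{3.4}$$

Consider the multilinear map $(U_1,\dots,U_J,f)\mapsto B(V_1',\dots,V_J')\Pi_\rho f$, where $V_j'=\chi(D/2\mu_j)(\langle x\rangle^{-3}U_j)$. By (3.4) it maps $(L^\infty)^J\times L^2\to L^2$ with norm $O(\rho^{-J})$. By Proposition 5 it maps $(L^2)^J\times L^r\to L^r$, for $r=1,\infty$, with norm $O(\prod\mu_j^\kappa)$.

The multilinear Riesz–Thorin theorem gives the required bound for simple $U_j$. It extends to $U_j\in L^q$ by (3.4), since $U_j\mapsto\langle x\rangle^3V_j'$ is continuous from $L^q$ to $L^\infty$. Finally take $U_j=\langle x\rangle^3V_j$, so that $V_j'=V_j$. ∎

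The next lemma is needed for the first Born term when $m\ge2$ and $p\in\{1,\infty\}$.

**Lemma 7.** *Let $\Psi_\rho=\phi_\rho(D/\rho)$, where the $\phi_\rho$ are bounded in $C^\infty$ and supported in $\frac12\le|\xi|\le2$. For finite sums over dyadic $\rho\ge2$ and all $1\le p\le\infty$,*
$$\Big\|\sum_\rho\Phi_\rho B(U_\rho)\Psi_\rho\Big\|_{p\to p}\lesssim\Big(\sum_\rho A_\rho^2\Big)^{1/2},\qquad A_\rho=\|\langle x\rangle^3U_\rho\|_{H^\kappa}.$$

*Proof.* By approximation, take $U_\rho$ Schwartz. Write $x-y=r\omega$ and $t=\omega\cdot(x+y)/2=\omega\cdot y+r/2$. By (3.3), the kernel of $B(U_\rho)$ is $b_\rho(x,y)=c\,r^{1-n}F_\rho(-t,\omega)$. Define
$$w(x,y)=r^{n-1}(1+t^2)=|x-y|^{n-3}\Big(|x-y|^2+\tfrac14\big(|x|^2-|y|^2\big)^2\Big).$$
Polar coordinates and the second inequality in (3.1), with $J=1$, give
$$\sup_y\int|b_\rho|^2w\,dx\lesssim A_\rho^2,\qquad\sup_y\int w^{-1}dx\lesssim1. \tag{3.5}$$
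We verify the Schur condition in $x$. The condition in $y$ is symmetric.

Split $b_\rho=b_\rho'+b_\rho''$, where $b_\rho'$ is the restriction to the set $\rho|x-y|<1+|x|+|y|$. On this set $r\lesssim\langle y\rangle/\rho$. Since $n\ge3$, we have $\int\langle a+\omega\cdot y\rangle^{-2}d\omega\lesssim\langle y\rangle^{-1}$ uniformly in $a$. So the integral of $w^{-1}$ over this set is $O(\rho^{-1})$. Hence $\int|b_\rho'|\,dx\lesssim\rho^{-1/2}A_\rho$, and these terms can be summed absolutely.

Suppose $\rho|x-y|\ge1+|x|+|y|$, and move $x$ and $y$ by a total distance $h$. Then $|x-y|$ changes by at most $\rho h\,r$, and $|x|^2-|y|^2$ changes by at most $(2\rho h+\rho^2h^2)r$. Thus $w$ increases by at most a factor $C(1+\rho h)^{n+1}$. By Minkowski's inequality, the kernel $k_\rho$ of $\Phi_\rho b_\rho''\Psi_\rho$ satisfies
$$\sup_y\int|k_\rho|^2w\,dx\lesssim A_\rho^2.$$

Fix $y$. Then $w=|x-y|^{n-3}\sum_{i=0}^n\pi_i(x)^2$ with polynomials $\pi_i$, and each $\pi_ik_\rho(\cdot,y)$ has Fourier support in $|\eta|\approx\rho$. The weight $|x-y|^{n-3}$ lies in the Muckenhoupt class $A_2$, uniformly in $y$. The weighted Littlewood–Paley inequality [K] therefore gives
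$$\int\Big|\sum_\rho k_\rho\Big|^2w\,dx\lesssim\sum_\rho A_\rho^2.$$
Cauchy–Schwarz and (3.5) complete the proof. ∎

## 4. Born terms of $H$

Let $T_Jf=\int K_{|\xi|}^Je_\xi\,\hat f(\xi)\,\bar d\xi$.

**Proposition 8.** *Under the hypotheses of Theorem 1(a), $T_J(1-\Pi_1)$ is bounded on $L^p$ for every $J\ge1$.*

*Proof.* If $m=\theta=1$, this follows from Proposition 5. Otherwise
$$\delta:=2m-1-\theta=\theta\kappa-s_p>0.$$
Let $s=\max(s_p,0)$ and
$$\|U\|_X=\|\langle x\rangle^3U\|_{W^{s,q}}+\|\langle x\rangle^3U\|_\infty.$$
Then $V\in X$; when $s=0$ this follows from the decay of $V$. The space $X$ is an algebra by the fractional Leibniz rule, and $\|\tau_y\|_{X\to X}\lesssim\langle y\rangle^3$.

Define
$$c_\rho(U)=\sum_{\mu\le16\rho}(\mu/\rho)^\delta\,\mu^{s_p}\|\langle x\rangle^3\Pi_\mu U\|_q.$$
Since $q\ge2$, we have $W^{s,q}\subset B^s_{q,q}$. The weight can be moved past the projections, because $\|\langle x\rangle^3\Pi_\mu\langle x\rangle^{-3}\Pi_\nu\|_{q\to q}\lesssim_L\min(\mu/\nu,\nu/\mu)^L$ for every $L$. Young's inequality for sequences gives
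$$\|(c_\rho(U))_\rho\|_{\ell^q}\lesssim\|U\|_X. \tag{4.1}$$

*Step 1: splitting the resolvent.* For $\rho/2\le|\xi|\le2\rho$, write
$$R_{|\xi|}=P'(|\xi|^2)^{-1}\Phi_\rho G_{|\xi|}+g_\rho(D,\xi). \tag{4.2}$$
Here $g_\rho$ is
$$\frac{Q(\eta,\xi)^{-1}-\phi(\eta/\rho)P'(|\xi|^2)^{-1}}{|\eta|^2-|\xi|^2},$$
multiplied by a smooth cutoff to $\rho/3\le|\xi|\le3\rho$. The numerator vanishes when $|\eta|=|\xi|$, so
$$|\partial_\eta^\alpha\partial_\xi^\gamma g_\rho|\lesssim(\rho+|\eta|)^{-2m-|\alpha|}\rho^{-|\gamma|}.$$
A dyadic decomposition in $\eta$ now gives, for every $L$,
$$g_\rho(D,\xi)=\int e^{iz\cdot\xi}\tau_y\,d\nu_\rho(y,z),\qquad\int\langle y\rangle^L\,d|\nu_\rho|\lesssim_L\rho^{-2m}. \tag{4.3}$$

*Step 2: chains containing only the first term of (4.2).* Let
$$\mathcal B_\rho(U_1,\dots,U_r)f=\int_0^\infty P'(\lambda^2)^{-r}\,\Phi_\rho G_\lambda U_r\cdots\Phi_\rho G_\lambda U_1(\Pi_\rho f)_\lambda\,d\lambda.$$
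The frequencies entering and leaving each $U_i$ are at most $8\rho$. We may therefore replace $U_i$ by $\sum_{\mu\le16\rho}\Pi_\mu U_i$.

Next write each $\Phi_\rho$ as a superposition of translations, and commute the translations to the right. This translates the potentials and $f$. The kernels of the $\Phi_\rho$ have uniformly bounded moments, and $\|P'(-\Delta)^{-r}\Phi_\rho\|_{p\to p}\lesssim\rho^{r(2-2m)}$. So Proposition 6 gives
$$\|\mathcal B_\rho(U_1,\dots,U_r)\|_{p\to p}\lesssim\prod_ic_\rho(U_i). \tag{4.4}$$

*Step 3: terms containing $g_\rho$.* Expand $T_J\Pi_\rho$ using (4.2). In a term with at least one factor $g_\rho$, insert (4.3) and commute the translations to the right. Adjacent potentials then multiply. We obtain a superposition of operators
$$U_0\,\mathcal B_\rho(U_1,\dots,U_r)\,\tau_z,\qquad 0\le r<J.$$
Here $U_1,\dots,U_r$ are products of translates of $V$, the function $U_0$ is such a product or $1$, and $\mathcal B_\rho=\Pi_\rho$ if $r=0$. By (4.1), (4.3), (4.4) and the properties of $X$, the term has norm $O(\rho^{-2m})$. This is summable in $\rho$.

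*Step 4: the main sum.* It remains to sum the operators $\mathcal B_\rho=\mathcal B_\rho(V,\dots,V)$, with $J$ arguments. Their input and output frequencies are comparable to $\rho$, and their norms are $O(c_\rho(V)^J)$.

For $2<p<\infty$, Littlewood–Paley theory and Hölder's inequality give
$$\Big\|\sum_\rho\mathcal B_\rho f\Big\|_p\lesssim\Big(\sum_\rho c_\rho^{2J}\|\Phi_\rho f\|_p^2\Big)^{1/2}\le\|(c_\rho^J)\|_{\ell^q}\Big(\sum_\rho\|\Phi_\rho f\|_p^p\Big)^{1/p}\lesssim\|f\|_p.$$
For $1<p<2$, apply the same argument to the adjoints.

For $p\in\{1,\infty\}$ we have $q=2$. If $J\ge2$, then $\sum c_\rho^J<\infty$ by (4.1). If $J=1$, apply Lemma 7 with
$$U_\rho=\rho^{2-2m}\chi(D/16\rho)V,\qquad\Psi_\rho=\rho^{2m-2}P'(-\Delta)^{-1}\Pi_\rho.$$
Here $A_\rho\lesssim c_\rho(V)$, which is square summable. ∎

## 5. The remainder, and the proof of Theorem 1

This section uses no smoothness of $V$. The first lemma reduces both the low-energy part and the tail of the Born series to a first Born term.

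**Lemma 9.** *Let $\rho\ge1$, and let $w(x,\xi)$ vanish for $|\xi|\ge\rho$. Assume that $n>2\ell$, or that $w$ vanishes for $|\xi|\le1$. Suppose $\|w(x,\cdot)\|_{\mathcal FL^1}\le a(x)$. Then for all $1\le p\le\infty$,*
$$\Big\|\int R_{|\xi|}w(\cdot,\xi)\,\hat f(\xi)\,\bar d\xi\Big\|_p\lesssim\rho^n\big(\|a\|_1+\|a\|_\infty\big)\|f\|_p.$$

*Proof.* Decompose $Q^{-1}=\sum_{\Lambda\in2^{\mathbb Z}}b_\Lambda$ smoothly, with $b_\Lambda$ supported in $\Lambda/2\le|(\eta,\xi)|\le2\Lambda$. By (2.2), $\|b_\Lambda\|_{\mathcal FL^1(\mathbb R^{2n})}\lesssim\Lambda^2/P(\Lambda^2)$.

Let $\Lambda\le8\rho$. The contribution of $b_\Lambda$ is $\int\tau_{-z}S_\Lambda[w(z,D)f]\,dz$, where
$$S_\Lambda f=\int b_\Lambda(D,\xi)G_{|\xi|}\delta_0\,\hat f(\xi)\,\bar d\xi.$$
Define $Z_\Lambda$ by $\hat Z_\Lambda=\chi(\cdot/4\Lambda)$. By the support of $b_\Lambda$, we may replace $\delta_0$ by $Z_\Lambda e_\xi$. Thus $S_\Lambda$ is a superposition of operators $\tau_yB(Z_\Lambda)\tau_{y'}$ with total mass $O(\Lambda^2/P(\Lambda^2))$.

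By scaling and Proposition 5, $\|B(Z_\Lambda)\|_{p\to p}\lesssim\Lambda^{n-2}$. The contribution of $b_\Lambda$ therefore has norm $O(\|a\|_1\Lambda^n/P(\Lambda^2))$. Under either assumption, these bounds sum to $O(\rho^n\|a\|_1)$.

Let $\Lambda>8\rho$. The symbol $\chi(\xi/\rho)b_\Lambda(\eta,\xi)/(|\eta|^2-|\xi|^2)$ is smooth and has $\mathcal FL^1$ norm $O(1/P(\Lambda^2))$. These terms together form a superposition, of bounded total mass, of operators $\tau_y\,w(x,D)\,\tau_{y'}$.

The operator $w(x,D)$ has norm at most $\|a\|_\infty$ on $L^\infty$. Its kernel is $O(\rho^na(x))$, so its norm on $L^1$ is $O(\rho^n\|a\|_1)$. Interpolation finishes the proof. ∎

Write $R_\lambda(x)$ for the convolution kernel of $R_\lambda$, and set
$$h_j(x)=|x|^{1-n}\mathbf 1_{|x|\le1}+\langle x\rangle^{(j-\frac{n-1}2)_+}.$$

**Lemma 10.** *For $j\ge0$ and $\lambda\ge1$, we have $|\partial_\lambda^jR_\lambda(x)|\lesssim\lambda^{C_j}h_j(x)$. If $n>2\ell$, then $|R_0(x)|\lesssim h_0(x)$ and*
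$$|(\lambda\partial_\lambda)^j(R_\lambda(x)-R_0(x))|\lesssim\lambda^{1/2}h_j(x)\qquad(0<\lambda\le2).$$

*Proof.* A symbol of order $-2$ has kernel $O(h_0)$, and so does an integrable symbol. This gives the bound for $R_0$.

Split the symbol of $R_\lambda$ using $\chi(\eta/2\lambda)$. The inner part has kernel
$$\lambda^nP(\lambda^2)^{-1}(G_1\varphi_\lambda)(\lambda x).$$
By (2.2), the functions $\varphi_\lambda$ and their $\lambda\partial_\lambda$ derivatives are bounded in $\mathcal S$. For $\varphi\in\mathcal S$, all derivatives of $G_1\varphi$ are $O(\langle x\rangle^{-(n-1)/2})$. Hence $(\lambda\partial_\lambda)^j$ of this kernel is
$$O\big(\lambda^nP(\lambda^2)^{-1}\langle\lambda x\rangle^{j-(n-1)/2}\big).$$
This suffices, because $\lambda^n/P(\lambda^2)\lesssim\lambda$ when $\lambda\le2$ and $n>2\ell$.

For $\lambda\ge1$, the outer part and its $\lambda$ derivatives are uniformly symbols of order $-2$.

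For $\lambda\le2$, subtract $1/P(|\eta|^2)$ from the outer part. The difference and its $\lambda\partial_\lambda$ derivatives are $O(\min(1,\lambda/|\eta|)^2|\eta|^{-2\ell})$. Their $L^1$ norms on $|\eta|\le20$ are therefore $O(\lambda^{1/2})$. On $|\eta|\ge10$ they equal $\lambda^2$ times a uniformly bounded symbol of order $-2$. ∎

**Proof of Theorem 1.** By rescaling $x$ and $P$, we may take $\lambda_0=1$. Choose $\epsilon>0$ small, and put
$$d=N-\tfrac{n-1}2+\epsilon,\qquad\sigma=N+\tfrac12+2\epsilon,\qquad Y=\langle x\rangle^dL^\infty\subset\mathcal H=L^2_{-\sigma}.$$
Since $n\ge N+1$, we can arrange that $\beta>2\sigma$ and $\beta-d>n$.

*Step 1: mapping properties of $K_\lambda$.* For $j\le N$, the operator $u\mapsto h_j*(|V||u|)$ is dominated by a constant times $\mathcal A+\mathcal C$, where
$$\mathcal Au=(|x|^{1-n}\mathbf 1_{|x|\le1})*(\langle x\rangle^{-\beta}|u|),\qquad\mathcal Cu=\langle x\rangle^d\int\langle y\rangle^{d-\beta}|u|\,dy.$$
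The operator $\mathcal C$ maps $\mathcal H$ to $Y$. The operator $\mathcal A$ preserves both spaces, and $\mathcal A^n$ maps $\mathcal H$ to $L^\infty$ by Young's inequality.

Consequently, $K_\lambda$ and its first $N$ derivatives are bounded on $Y$, and any product of $n$ of them maps $\mathcal H$ to $Y$. The bounds are those supplied by Lemma 10. The derivatives exist in operator norm, because of the spare $\epsilon$ in $d$ and the case $j=N+1$ of that lemma.

Derivatives of $K_{|\xi|}e_\xi$ are controlled in $Y$ by
$$\int h_j(x-y)\langle y\rangle^{|\gamma|-\beta}dy\lesssim\langle x\rangle^d\qquad(j+|\gamma|\le N). \tag{5.1}$$
This is where we use $\beta>n+N$.

*Step 2: high energies.* By (H1) and (2.3), $(1+K_\lambda)^{-1}$ and its first $N$ derivatives are uniformly bounded on $\mathcal H$ for $\lambda\ge1$. For $M>n$, write
$$\psi_\xi=\sum_{J=0}^M(-K)^Je_\xi+(-1)^{M+1}R_{|\xi|}VK^M\psi_\xi,\qquad K=K_{|\xi|}.$$
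Proposition 8 handles the finite sum. For the last term, factor
$$K^M\psi_\xi=K^n\cdot K^{M-n-1}(1+K)^{-1}\cdot Ke_\xi.$$
Apply Step 1 to the outer factors and (2.3) to the middle one. This gives
$$\|\partial_\xi^\alpha(K^M\psi_\xi)\|_Y\lesssim_M|\xi|^{C-M}\qquad(|\alpha|\le N,\ |\xi|\ge1),$$
with $C$ independent of $M$. By (2.1), the piece with $|\xi|\approx\rho$ satisfies Lemma 9 with $a(x)\lesssim\rho^{C+N-M}\langle x\rangle^{d-\beta}$. For large $M$, the resulting bounds are summable in $\rho$. This proves (a).

*Step 3: low energies.* Assume (H2). The operator $K_0$ is compact on $\mathcal H$: it is the sum of a Hilbert–Schmidt operator and a local, weakly singular operator with a decaying coefficient. By Step 1, a null vector of $1+K_0$ lies in $Y$. It is then bounded, because $|R_0(x)|\lesssim h_0(x)$. So (H2) implies that $1+K_0$ is invertible.

By Lemma 10, $K_\lambda$ is norm continuous at $\lambda=0$. Thus $(1+K_\lambda)^{-1}$ is uniformly bounded on $\mathcal H$ for $0\le\lambda\le2$, and (2.5) extends to all $\hat f\in C_c^\infty$. The inverse is also uniformly bounded on $Y$, since
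$$(1+K)^{-1}=\sum_{j<n}(-K)^j+(-K)^n(1+K)^{-1}.$$

Call a Banach-space-valued function $u(\xi)$ *good* if
$$|\xi|^{|\alpha|}\,\|\partial^\alpha(u(\xi)-u(0))\|\lesssim|\xi|^{1/2}\qquad(|\alpha|\le N,\ 0<|\xi|\le2).$$
Products of good functions are good, as are uniformly bounded inverses. By Lemma 10 and (5.1), $K_{|\xi|}$ is good as an operator on $Y$, and $K_{|\xi|}e_\xi$ is good in $Y$. Hence
$$u_\xi=\psi_\xi-e_\xi=-(1+K_{|\xi|})^{-1}K_{|\xi|}e_\xi$$
is good in $Y$.

Fix $x$, and apply (2.1) to $u_\xi(x)-u_0(x)$ on dyadic annuli in $\xi$. The bounds sum geometrically, so $\|\chi(\xi)u_\xi(x)\|_{\mathcal FL^1_\xi}\lesssim\langle x\rangle^d$. Also $\|\chi(\xi)e_\xi(x)\|_{\mathcal FL^1_\xi}=\|\check\chi\|_1$.

Lemma 9 therefore applies to $w(x,\xi)=\chi(\xi)V(x)\psi_\xi(x)$, with $a\lesssim\langle x\rangle^{d-\beta}$. Since $\psi_\xi=e_\xi-R_{|\xi|}V\psi_\xi$, the operator $W\Pi_1$ is bounded on every $L^p$.

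The hypotheses are the same for $p$ and $p'$, so the bound for $W^*$ follows by duality. ∎

## 6. Sharpness

Let $V$ be bounded and compactly supported. Write $H_0(\xi)$ for the symbol of $H_0$, and put $A(\eta,\xi)=\langle V\psi_\xi,e_\eta\rangle$. Suppose $\hat f,\hat g\in C_c^\infty$ have energies in an interval containing no critical values or eigenvalues. By (2.5),
$$\langle(1-W)f,g\rangle=\iint\frac{A(\eta,\xi)\,\hat f(\xi)\,\overline{\hat g(\eta)}}{H_0(\eta)-H_0(\xi)-i0}\,\bar d\eta\,\bar d\xi.$$

Let $\varphi$ be smooth, with $\varphi'>0$ on that interval. Put $f^T=e^{-iT\varphi(H_0)}f$ and $g^T=e^{-iT\varphi(H_0)}g$. The function $A$ is smooth in $\eta$, and $e^{iTr}/(r-i0)\to2\pi i\,\delta(r)$ as $T\to+\infty$. Hence
$$\lim_{T\to\infty}\langle(1-W)f^T,g^T\rangle=2\pi i\iint\delta\big(H_0(\eta)-H_0(\xi)\big)A(\eta,\xi)\,\hat f(\xi)\,\overline{\hat g(\eta)}\,\bar d\eta\,\bar d\xi. \tag{6.1}$$
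This formula also holds for $H_0=\Delta^2+\Delta$.

Let $E_\lambda a(x)=\int_{S^{n-1}}e^{i\lambda x\cdot\omega}a(\omega)\,d\omega$.

**Lemma 11.** *Suppose $W$ is bounded on $L^p$. There is a constant $C$ such that, for all large $\lambda$ and all $a,b\in C^\infty(S^{n-1})$,*
$$\lambda^{n-2m}\,\big|\langle V(1+R_\lambda V)^{-1}E_\lambda a,E_\lambda b\rangle\big|\le C\|a\|_{L^p(S^{n-1})}\|b\|_{L^{p'}(S^{n-1})}. \tag{6.2}$$

*Proof.* By (2.3), $H$ has no large eigenvalues. Choose $\varphi$ so that $\varphi(H_0)=|D|$, and take
$$\hat f(r\omega)=r^{-\frac{n-1}2}h(r)a(\omega),\qquad\hat g(r\omega)=r^{-\frac{n-1}2}h(r)b(\omega),$$
with $h\in C_c^\infty$ supported near $\lambda$.

For $|x|\ge T/2$, stationary phase on the sphere and integration by parts in $r$ give, for every $L$,
$$f^T(x)=c_n|x|^{-\frac{n-1}2}\Big(a(x/|x|)\,\check h(|x|-T)+O\big(T^{-1}\langle|x|-T\rangle^{-L}\big)\Big).$$
For $|x|\le T/2$ we have $f^T=O(T^{-L})$. The same holds for $g^T$. The powers of $T$ cancel in the product of the norms, so
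$$\|f^T\|_p\|g^T\|_{p'}\longrightarrow|c_n|^2\|\check h\|_p\|\check h\|_{p'}\|a\|_p\|b\|_{p'}.$$
The right side of (6.1) is a nonzero constant times
$$\int|h(r)|^2\,\frac{r^{n-2}}{P'(r^2)}\,\langle V(1+R_rV)^{-1}E_ra,E_rb\rangle\,dr.$$
Take $h(r)=\varepsilon^{-1/2}h_*((r-\lambda)/\varepsilon)$ with $h_*$ fixed. The product $\|\check h\|_p\|\check h\|_{p'}$ does not depend on $\varepsilon$ or $\lambda$. Letting $\varepsilon\to0$ proves (6.2). ∎

**Proof of Theorem 2.** Fix a nonzero $\zeta\in C_c^\infty$ with $\zeta\ge0$, supported in the interior of $\Omega$. The functions
$$V_\lambda(x)=\lambda^{-s}\zeta(x)\cos\big(\lambda(|x|-x_1)\big),\qquad\lambda\ge1,$$
are bounded in $C^s$.

Let $a_\lambda\ge0$ be a bump function of integral $1$ on the cap of radius $c_0/\lambda$ about $(1,0,\dots,0)$. Let $b_\lambda$ be the constant $\lambda^{(n-1)/2}$. On $\Omega$,
$$E_\lambda a_\lambda=e^{i\lambda x_1}+O(c_0),\qquad E_\lambda b_\lambda=c\,|x|^{-\frac{n-1}2}\cos\Big(\lambda|x|-\frac{(n-1)\pi}4\Big)+O(\lambda^{-1}).$$
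Expanding the cosines in $\langle V_\lambda E_\lambda a_\lambda,E_\lambda b_\lambda\rangle$ produces the phases $0$, $2\lambda|x|$, $2\lambda x_1$ and $2\lambda(x_1-|x|)$. The last three have nonzero gradient almost everywhere, so they contribute $o(\lambda^{-s})$. For a small fixed $c_0$ and all large $\lambda$, we obtain
$$|\langle V_\lambda E_\lambda a_\lambda,E_\lambda b_\lambda\rangle|\gtrsim\lambda^{-s}. \tag{6.3}$$

If $p<2$, then $\|a_\lambda\|_p\|b_\lambda\|_{p'}\approx\lambda^{(n-1)(3/2-1/p)}$. Therefore
$$\frac{\lambda^{n-2m}\,\lambda^{-s}}{\|a_\lambda\|_p\|b_\lambda\|_{p'}}\approx\lambda^{s_p-s}\to\infty. \tag{6.4}$$
If $p>2$, interchange $a_\lambda$ and $b_\lambda$. Then (6.3) and (6.4) hold again.

We conclude by a category argument, in the spirit of [GV, EGG]. By (2.3), we can choose an increasing sequence $\lambda_M\to\infty$ such that $M\|R_\lambda\|_{L^2(\Omega)\to L^2(\Omega)}\le\frac12$ for $\lambda\ge\lambda_M$. Let $\mathcal E_M$ be the set of $V$ with $\|V\|_{C^s}\le M$ for which (6.2) holds with $C=M$ for all $\lambda\ge\lambda_M$. These sets are closed. By Lemma 11, their union contains every $V$ for which $W$ is bounded on $L^p$.

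Suppose that $U$ is an interior point of $\mathcal E_M$. For a fixed small $\varepsilon>0$, the potential $V=U+\varepsilon V_\lambda$ lies in $\mathcal E_M$ for all $\lambda$. As operators on $L^2(\Omega)$,
$$V(1+R_\lambda V)^{-1}-U(1+R_\lambda U)^{-1}=(1+VR_\lambda)^{-1}\varepsilon V_\lambda(1+R_\lambda U)^{-1}=\varepsilon V_\lambda+O(\lambda^{-s-1}).$$
The functions $E_\lambda a_\lambda$ and $E_\lambda b_\lambda$ are bounded on $\Omega$. Applying (6.2) to both $V$ and $U$ now contradicts (6.3) and (6.4). So each $\mathcal E_M$ is nowhere dense.

Finally, $s_p>0$ forces $n>4m-1>2\ell$. By Lemma 10 and (2.3), $\sup_{\lambda\ge0}\|K_\lambda\|_{\mathcal H\to\mathcal H}<1$ for all small $V$ supported in $\Omega$. This gives (H1) and (H2). ∎

Corollary 3 follows from Theorems 1 and 2, interpolation, and the intertwining identity.

## 7. The operator $\Delta^2+\Delta$

We prove Theorem 4. Each energy $E\in(-\frac14,0)$ corresponds to two spheres, with radii $r_1(E)<r_2(E)$ satisfying $r_1^2+r_2^2=1$. Fix such an $E$ that is not an eigenvalue of $H$. The free resolvent at $E+i0$ is
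$$R=c\,(G_{r_2}-G_{r_1}^*),\qquad c=(r_2^2-r_1^2)^{-1}.$$

**Lemma 12.** *There exist $\xi_0,\eta_0$ with $|\xi_0|=r_1$, $|\eta_0|=r_2$ and $A(\eta_0,\xi_0)\ne0$.*

*Proof.* Suppose not. Work in $L^2(\mathbb B)$, where $\mathbb B$ is a ball containing the support of $V$. Let $\mathcal N_j$ be the closed subspace of solutions of $(\Delta+r_j^2)u=0$.

Plane waves span a dense subspace of $\mathcal N_j$. Indeed, by the Paley–Wiener theorem, a function orthogonal to all of them equals $(\Delta+r_j^2)v$ with $v\in H_0^2(\mathbb B)$. Hence
$$V(1+RV)^{-1}\mathcal N_1\perp\mathcal N_2. \tag{7.1}$$

Let $\Gamma_j$ be convolution with any fundamental solution of $-\Delta-r_j^2$, and put $\tilde R=c(\Gamma_2-\Gamma_1)$. We claim that (7.1) holds with $\tilde R$ in place of $R$, provided $1+\tilde RV$ is invertible.

We have $R-\tilde R=D_1+D_2$, where $D_j$ is convolution with a global solution of $(\Delta+r_j^2)u=0$. Thus $D_j$ is compact, has range in $\mathcal N_j$, and annihilates $\mathcal N_j^\perp$. For $u\in\mathcal N_1$ and $\psi=(1+RV)^{-1}u$, (7.1) gives
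$$(1+\tilde RV)\psi=u-D_1V\psi=:Lu.$$
The operator $L$ on $\mathcal N_1$ is the identity plus a compact operator. It is injective, since $Lu=0$ forces $\psi=0$. So it is onto, which proves the claim.

We now use complex exponentials, following Sylvester and Uhlmann [SU]. Fix $k\neq0$ and a unit vector $e\perp k$. Since $n\ge3$, for large $\tau$ there are real vectors $\alpha_1,\alpha_2\perp e$ with
$$\alpha_2-\alpha_1=k,\qquad|\alpha_j|^2=r_j^2+\tau^2.$$
Then $\zeta_j=\alpha_j+i\tau e$ satisfies $\zeta_j\cdot\zeta_j=r_j^2$. We can choose $\Gamma_j$ so that $e^{-i\zeta_j\cdot x}\Gamma_je^{i\zeta_j\cdot x}$ has norm $O(1/\tau)$ on $L^2(\mathbb B)$; see [SU] and [Hö, Theorem 10.3.7].

It follows that $e^{\tau e\cdot x}\tilde Re^{-\tau e\cdot x}$ has norm $O(1/\tau)$. Thus $1+\tilde RV$ is invertible, and the claim gives
$$0=\int e^{-i\zeta_2\cdot x}\,V(1+\tilde RV)^{-1}e^{i\zeta_1\cdot x}\,dx=\hat V(k)+O(1/\tau).$$
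Hence $V=0$, a contradiction. ∎

**Proof of Theorem 4.** Take $\hat f$ and $\hat g$ to be nonnegative bump functions with small supports about $\xi_0$ and $\eta_0$. By Lemma 12 and continuity of $A$, the right side of (6.1) is nonzero.

Let $p<2$, and choose $\varphi(E)=-r_1(E)$, which is increasing. Then
$$f^T=e^{iT|D|}f,\qquad g^T=e^{iT\sqrt{1-|D|^2}}g.$$
The first function is a half-wave, so $\|f^T\|_1\lesssim T^{(n-1)/2}$. The phase $\sqrt{1-|\eta|^2}$ has nondegenerate Hessian, so $\|g^T\|_\infty\lesssim T^{-n/2}$. Interpolating with conservation of the $L^2$ norm gives
$$\|f^T\|_p\,\|g^T\|_{p'}\lesssim T^{(n-1)/q}\,T^{-n/q}\to0.$$
By (6.1), $W$ cannot be bounded on $L^p$.

For $p>2$, choose $\varphi(E)=r_2(E)$. Then $f^T=e^{-iT\sqrt{1-|D|^2}}f$ and $g^T=e^{-iT|D|}g$. The same two estimates apply with the roles reversed. ∎
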